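\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\def\K{K\"ahler }
\def\KR{K\"ahler--Ricci }
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\BK{\mathrm{BK}}
\def\tr{\operatorname{tr}}
\def\p{\partial}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\e{\varepsilon}
\def\C{\mathbb{C}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Smoothing singular K\"ahler metrics]{Smoothing singular K\"ahler metrics with bisectional curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the \KR flow turns a lower bound for the bisectional curvature in the sense of currents into a pointwise lower bound, if the initial metric has holomorphic charts of uniform size at all scales. No approximation by smooth metrics with a curvature bound is assumed. The condition on charts is also necessary, so we obtain an intrinsic characterization of the compact non-collapsed Gromov--Hausdorff limits of \K manifolds with bisectional curvature bounded from below. As applications, we extend Mok's uniformization theorem to singular metrics, and we smooth and uniformize non-negatively curved polyhedral \K metrics on complex manifolds.
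\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the following question: which singular spaces are limits of \K manifolds with a lower curvature bound? We begin with the notion of curvature bound that we will use. For a Hermitian metric $g$ on a complex manifold $X$, let $H(z,\xi)=g^{i\bar j}(z)\xi_i\bar\xi_j$ be the dual norm, viewed as a function on $T^*X$. We abbreviate plurisubharmonic to psh.

\begin{defn}\label{d-BK}
A \emph{singular \K metric} on $X$ is a closed $(1,1)$-current $\omega_0$ with continuous local potentials whose coefficients $g_0$ are locally integrable and positive definite almost everywhere. Let $H_0$ be its dual norm and let $K\ge0$. We write $\BK(\omega_0)\ge-K$ if, for every local potential $\varphi$ of $\omega_0$, the function $\log H_0+K\varphi$ agrees almost everywhere with a psh function.
\end{defn}

For $K=0$ this is Griffiths semipositivity of a singular metric in the sense of Berndtsson--P\u aun \cite{BP}. For a smooth metric it says that $R(V,\bar V,W,\bar W)\ge-K|V|^2|W|^2$, which is the usual condition up to a factor at most $2$ in $K$. We define $d_{\omega_0}$ as the supremum of the distance functions of the continuous Hermitian metrics $h\le g_0$.

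\begin{defn}\label{d-charts}
A singular \K metric $\omega_0$ has \emph{$\Lambda$-uniform charts} if for each $r\in(0,1]$ there is a smooth Hermitian metric $h_r\le g_0$ with the following property. Every point is the center of a holomorphic coordinate ball $\{|z|<2r\}$, called an \emph{$r$-chart}, on which
\begin{enumerate}
\item $\Lambda^{-1}I\le h_r\le\Lambda I$ and $r|\p h_r|+r^2|\p\bar\p h_r|\le\Lambda$;
\item $\omega_0=\ddb\varphi$ with $|\varphi|\le\Lambda r^2$.
\end{enumerate}
\end{defn}

This condition involves no derivative of $g_0$, and it allows $g_0$ to be unbounded. It holds if $g_0$ is uniformly equivalent to a smooth metric. It also holds for polyhedral metrics, see Section \ref{s-app}.

By Gromov's theorem, compact \K manifolds of a fixed dimension with $\BK\ge-1$ and bounded diameter subconverge to a metric space. The limit is \emph{non-collapsed} if the volumes are bounded away from zero. Liu \cite{Liu} showed that a non-collapsed limit is a normal complex space. By Bamler--Cabezas-Rivas--Wilking \cite{BCRW} and Lee--Tam \cite{LT}, it is a complex manifold and is the initial datum of a \KR flow. Lott \cite{Lott} then found a synthetic curvature bound which such limits satisfy. All of these results go from smooth manifolds to singular spaces. We prove a converse.

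\begin{thm}\label{t-GH}
Let $(Z,d)$ be a compact metric space.
\begin{enumerate}
\item[{\bf(I)}] $Z$ is a non-collapsed Gromov--Hausdorff limit of compact \K $n$-folds with $\BK$ uniformly bounded from below if and only if $Z$ is isometric to $(X,d_{\omega_0})$, where $X$ is a compact complex $n$-fold and $\omega_0$ is a singular \K metric with uniform charts and $\BK(\omega_0)\ge-K$ for some $K$.
\item[{\bf(II)}] One can take $K=0$ if and only if $Z$ is a non-collapsed limit of \K $n$-folds with $\BK\ge-\e_i$ and $\e_i\to0$. In this case $Z$ is also a limit of smooth \K metrics on $X$ with $\BK\ge0$.
\end{enumerate}
\end{thm}

The Riemannian counterpart is the problem of smoothing Alexandrov spaces. The Ricci flow has been used for this on surfaces by Richard \cite{Ri}, and at positively curved isolated conical points by Gianniotis--Schulze \cite{GS}. The general theorems of \cite{BCRW,LT,ST} require a smooth approximation with a lower curvature bound, and here that is exactly what has to be produced. Mollification does not produce it: a mollified potential gives a \K metric without the curvature bound, and a mollified dual norm keeps the bound but is no longer K\"ahler. We use the flow itself.

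\begin{thm}\label{t-flow}
For all $n$ and $\Lambda$ there are $T,C>0$ such that the following holds. Let $\omega_0$ be a singular \K metric on a compact complex $n$-fold $X$, with $\Lambda$-uniform charts and $\BK(\omega_0)\ge-K$, where $0\le K\le1$. Then there is a smooth \KR flow $g(t)$ on $X\times(0,T]$ with
$$
\BK(g(t))\ge-CK,\qquad|\Rm(g(t))|\le Ct^{-1},\qquad \mathrm{inj}(g(t))\ge\sqrt{t/C}.
$$
As $t\to0$, we have $g(t)\to g_0$ in $L^1$ and $d_{g(t)}\to d_{\omega_0}$ uniformly.
\end{thm}

For $K=0$ this extends to singular initial data the theorem of Bando \cite{Ba} and Mok \cite{Mok} that the flow preserves $\BK\ge0$. Their proof applies the maximum principle to the curvature tensor, which is not available here. Our starting point is that the flow can be written as a scalar equation on $T^*X$:
\begin{equation}\label{e-main}
\p_tH=|\Pi|^2_{\p\bar\p H}.
\end{equation}
Here $\Pi$ is the holomorphic Poisson bivector of $T^*X$, and its norm is taken with respect to the complex Hessian of $H$. Since $\Pi$ is holomorphic, \eqref{e-main} propagates the sub-mean value inequality on holomorphic discs, and that inequality makes sense for singular data.

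This use of discs is a complex version of the convex envelope method of Alvarez--Lasry--Lions \cite{ALL}, in the spirit of Poletsky \cite{Po}. For non-K\"ahler $H$, equation \eqref{e-main} is closely related to the Hermitian curvature flow of Ustinovskiy \cite{U}. The last step of our proof uses the integral method of \cite{BCRW}.

Combining Theorem \ref{t-flow} with Mok's solution of the generalized Frankel conjecture \cite{Mok}, we obtain the following.

\begin{cor}\label{c-Mok}
Suppose that a compact complex manifold $X$ carries a singular \K metric with uniform charts and $\BK\ge0$. Then its universal cover is biholomorphic to the product of some $\C^k$ and a compact Hermitian symmetric space.
\end{cor}

Polyhedral \K metrics were introduced by Panov \cite{Pa}, and many examples on $\mathbb{CP}^n$ come from \cite{CHL}. Here a \emph{polyhedral \K metric on a complex manifold} means a polyhedral length metric, inducing the given topology, with two properties. It is a flat \K metric outside a divisor. Outside an analytic set of codimension two, it is locally the product of $\C^{n-1}$ and a flat cone of real dimension two.

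\begin{cor}\label{c-PK}
Let $d$ be a polyhedral \K metric on a compact complex manifold $X$, with all cone angles at most $2\pi$. Then $d$ is a uniform limit of distance functions of smooth \K metrics with $\BK\ge0$. Moreover, the universal cover of $X$ is biholomorphic to $\C^k\times\mathbb{CP}^{n_1}\times\dots\times\mathbb{CP}^{n_l}$.
\end{cor}

This is a \K version of Petrunin's smoothing problem for non-negatively curved polyhedral spaces \cite{Pe}, which is solved in real dimension three in \cite{LMPS}. No condition on the higher codimension strata is imposed.

We point out two limitations. Uniform charts are necessary in Theorem \ref{t-GH}, but we do not know whether they already follow from the curvature bound. Also, for $K>0$ the smooth metrics satisfy the bound $-CK$ rather than $-K$.

Section \ref{s-exist} constructs the flow and describes its behavior as $t\to0$. Section \ref{s-disc} contains the maximum principle on discs. Theorem \ref{t-flow} is proved in Section \ref{s-curv}, and the other results in Section \ref{s-app}. The appendix states the main results that we quote.

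\section{Existence of the \KR flow}\label{s-exist}

In Sections \ref{s-exist}--\ref{s-curv}, $\omega_0$ is as in Theorem \ref{t-flow}. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $\Lambda$. The flow is $\p_tg_{i\bar j}=-R_{i\bar j}$, and $\Delta=g^{i\bar j}\p_i\p_{\bar j}$.

We always use the representative of $H_0$ for which $\log H_0+K\varphi$ is psh. The function $e^{K\varphi}H_0$ is the decreasing limit of its mollifications in $z$. Hence $H_0$ is upper semicontinuous, and it is a semipositive Hermitian form on each fiber.

By Lemma \ref{a-Rich}, we can write $\omega_0=\hat\omega+\ddb v_0$ with $\hat\omega$ \K and $v_0$ continuous. Let $g(t)$ be the flow given by Lemma \ref{a-weak}. If $\varphi$ is a local potential of $\omega_0$, then
$$\varphi_t=\varphi+\int_0^t\log\det g(s)\,ds$$
is a local potential of $g(t)$.

\begin{lma}\label{l-basic}
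There is $c>0$ such that $g(t)$ exists on $(0,c]$ and the following hold for all $r\in(0,1]$.
\begin{enumerate}
\item[(a)] $g(t)\ge ch_r$ for $t\le cr^2$, and $g(cr^2)\le Ch_r$.
\item[(b)] $|\nabla^k\Rm|\le C_kt^{-1-k/2}$ and $\mathrm{inj}(g(t))\ge\sqrt{t/C}$.
\item[(c)] On $\{|z|\le3r/2\}$ in an $r$-chart, for $t\le cr^2$, we have $|\varphi_t|+t|\log\det g(t)|\le Cr^2$. On this set, the coordinate derivatives of any fixed order of $g(t)$, $g(t)^{-1}$ and $\varphi_t$ are bounded by a power of $1/t$.
\end{enumerate}
\end{lma}

\begin{proof}
By Lemmas \ref{a-Rich} and \ref{a-weak}, $g(t)$ is a limit of smooth flows whose initial metrics are at least $h_r/2$. For these flows, the Chern--Lu inequality gives
$$(\p_t-\Delta)\tr_gh_r\le Cr^{-2}(\tr_gh_r)^2.$$
The lower bound in (a) follows. In an $r$-chart it implies $\varphi_t\ge-Cr^2$. The function
$$Cr^2+Ct-(n+1)(r^2+t)\log\big(1-|z|^2/4r^2\big)$$
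is a supersolution of $\p_t\varphi=\log\det\varphi_{i\bar j}$ which is infinite on the boundary. Hence $\varphi_t\le Cr^2$ for $|z|\le7r/4$.

The scalar curvature satisfies $R\ge-n/t$, that is, $\p_t^2\varphi_t\le n/t$. Integrating twice,
$$t\log\det g(t)\le\varphi_t-\varphi+nt.$$
So $g(t)$ is uniformly equivalent to the Euclidean metric on $\{|z|\le 7r/4\}$ for $t\in[cr^2/4,cr^2]$. The interior estimates of \cite{SW} bound all of its derivatives at scale $r$ for $t\ge cr^2/2$. As $r$ is arbitrary, this proves (a) and (b), and it shows that no singularity forms up to time $c$. The rest of (c) follows by integrating the flow backwards from time $cr^2$, using (b).
\end{proof}

Let $H(z,\xi,t)$ be the dual norm of $g(t)$. In a chart, define
\begin{equation}\label{e-U}
\psi=K\big(\varphi_t-t\log\det g(t)+nt\big),\qquad U=\log H+\psi .
\end{equation}
A direct computation gives
\begin{equation}\label{e-psi}
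\p_t\psi=\Delta\psi,\qquad \ddb\psi=K(\omega(t)+t\,\Ric),\qquad \p_tU=\rho+\Delta\psi,
\end{equation}
where $\rho=\Ric(\xi,\bar\xi)/H$. By Lemma \ref{l-basic}, $|\Delta\psi|\le C$ and $\psi\to K\varphi$ locally uniformly as $t\to0$. We put $U_0=\log H_0+K\varphi$, which is psh.

\begin{lma}\label{l-initial}
\begin{enumerate}
\item[(a)] $\limsup H(z',\xi',t)\le H_0(z,\xi)$ as $(z',\xi',t)\to(z,\xi,0)$.
\item[(b)] $g(t)\to g_0$ in $L^1$ as $t\to0$.
\item[(c)] $U_0\le U(\cdot,t)$ for all $t\in(0,c]$.
\end{enumerate}
\end{lma}

\begin{proof}
(a) Let $Q>H_0$ be a continuous Hermitian form on $T^*X$, and let $\e>0$. By Lemma \ref{a-Rich}, we can choose approximating flows with dual norms $H_j(\cdot,0)\le Q+\e$ on unit covectors. By the Chern--Lu inequality, the $H_j$ are uniformly bounded for a short time. For a covector $\xi$ with constant coefficients, $(\p_t-\Delta)H_j(\cdot,\xi,\cdot)\le0$. Comparison with
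$$Q(z,\xi)+2\e+C_\e(|z'-z|^2+C_\e t)$$
shows that the upper limit is at most $Q(z,\xi)+2\e$. Since $H_0$ is upper semicontinuous, $Q(z,\cdot)$ can be taken arbitrarily close to $H_0(z,\cdot)$.

(b) By (a), $\liminf g(t)\ge g_0$ almost everywhere. Also $\int\omega(t)\wedge\hat\omega^{n-1}\to\int\omega_0\wedge\hat\omega^{n-1}$. These two facts imply convergence in $L^1$.

(c) We first show that the scalar curvature is bounded from below. In this part, constants may depend on $\omega_0$. By Lemma \ref{l-basic}(a), $g(t)\le Cg_0$. By Fatou's lemma, $\det g_0$ is integrable. Hence $\det g(t)\to\det g_0$ in $L^1$. Since the potentials converge uniformly, the Bedford--Taylor measure of $\omega_0$ is the absolutely continuous measure defined by $\det g_0$. Thus
$$(\hat\omega+\ddb v_0)^n=e^{nv_0-f}\hat\omega^n,\qquad f=nv_0+\log(\det\hat g\,\det H_0).$$
The function $\log\det H_0+nK\varphi$ is psh and $K\le1$, so $f$ is $A\hat\omega$-psh for some $A$. Choose smooth $A\hat\omega$-psh functions $f_j\downarrow f$, see \cite{BK}. By the Aubin--Yau theorem, we can solve
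$$\omega_j^n=e^{nv_j-f_j}\hat\omega^n,\qquad\omega_j=\hat\omega+\ddb v_j .$$
By the comparison principle, the $v_j$ decrease and satisfy $v_j\ge v_0$. Their limit solves the same equation as $v_0$, so it equals $v_0$. The convergence is uniform by Dini's theorem.

We have $\Ric(\omega_j)\ge-n\omega_j-C\hat\omega$. The Chern--Lu inequality, applied to $\log\tr_{\omega_j}\hat\omega-Cv_j$, gives $\tr_{\omega_j}\hat\omega\le C$. Therefore $R(\omega_j)\ge-C$. This bound is preserved by the flows starting from $\omega_j$, so $R(g(t))\ge-C$.

Now let $w(z,t)=\max_{\xi\ne0}(U_0-U)(z,\xi,t)$. This function does not depend on the chart. It is upper semicontinuous and bounded from above, and $w\to0$ in measure as $t\to0$.

We claim that $w$ is a viscosity subsolution of the heat equation. Suppose that a smooth function $v$ touches $w$ from above at $(z,t)$, for times at most $t$. Then $U+v$ touches the psh function $U_0$ from above at some $(z,\xi,t)$. At this point the complex Hessian of $U+v$ is non-negative, and its trace over the horizontal directions gives $\rho+\Delta\psi+\Delta v\ge0$. Also $\p_t(U+v)\le0$ there. By \eqref{e-psi}, $\p_tv\le\Delta v$, which proves the claim.

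Comparing with solutions of the heat equation and using $R\ge-C$, we obtain for $s<t$
$$\int_Xw^+(t)\,dV_t\le e^{Ct}\int_Xw^+(s)\,dV_s .$$
The right side tends to $0$ as $s\to0$, because $dV_s\le C\,dV_0$. So $U_0\le U(\cdot,t)$ almost everywhere, and then everywhere because $U_0$ is psh.
\end{proof}

\section{A maximum principle on holomorphic discs}\label{s-disc}

Let $\Pi=\sum_i\p_{z_i}\wedge\p_{\xi_i}$. For a Hermitian form $A$ on a tangent space of $T^*X$, let $F(A)$ be the square norm of $\Pi$ in the induced form on $\Lambda^2$:
\begin{equation}\label{e-F}
F(A)=\sum_{i,j}\Big[A(\p_{z_i},\p_{z_j})A(\p_{\xi_i},\p_{\xi_j})-A(\p_{z_i},\p_{\xi_j})A(\p_{\xi_i},\p_{z_j})\Big].
\end{equation}
This does not depend on the coordinates $z$, and $F(A)\ge0$ if $A\ge0$. For a real function $V$ on $T^*X$, we write
$$A[V]=e^{-V}\p\bar\p e^V=\p\bar\p V+|\p V|^2,$$
where $|\p V|^2$ denotes the Hermitian form of rank at most one.

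\begin{lma}\label{l-F}
Let $H$ be the dual norm of a smooth \K metric, let $w$ be a smooth function on $X$, and let $V=\log H+w$. At any point with $\xi\neq0$:
\begin{enumerate}
\item[(a)] $H\cdot F(A[V])\le\rho+\Delta w+|\p w|_g^2$.
\item[(b)] If $\hat A\ge0$ and $\hat A\ge A[V]$, then $H\cdot F(\hat A)\ge\rho+\Delta w$.
\end{enumerate}
\end{lma}

\begin{proof}
Use holomorphic normal coordinates. The blocks of $A=A[V]$ are
\begin{gather*}
A(\p_{z_i},\p_{z_j})=\frac{R_{i\bar j}(\xi,\bar\xi)}H+w_{i\bar j}+w_iw_{\bar j},\\
A(\p_{z_i},\p_{\xi_j})=\frac{w_i\xi_j}H,\qquad A(\p_{\xi_i},\p_{\xi_j})=\frac{\delta_{ij}}H .
\end{gather*}
So $HF(A)=\rho+\Delta w+|\p w|^2-|\sum_i w_i\bar\xi_i|^2/H$. This proves (a). Taking $w=0$, it also proves \eqref{e-main}.

For (b), let $S(Y)=\min_\eta A(Y+\eta,Y+\eta)$, where $Y$ lies in the span of the $\p_{z_i}$ and $\eta$ ranges over the span of the $\p_{\xi_i}$. Then $S_{i\bar j}=R_{i\bar j}(\xi,\bar\xi)/H+w_{i\bar j}$. Define $\hat S$ from $\hat A$ in the same way. Then $\hat S\ge S$, $\hat S\ge0$ and $\hat A-\hat S\ge0$. By \eqref{e-F},
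$$F(\hat A)=F(\hat A-\hat S)+\sum_{i,j}\hat S_{i\bar j}\,\hat A(\p_{\xi_i},\p_{\xi_j})\ge\frac{\tr\hat S}H\ge\frac{\tr S}H .\qedhere$$
\end{proof}

A \emph{disc} is a bounded holomorphic map $D=(z,\xi)$ from the unit disc to $\C^n\times\C^n$ such that $\xi(0)\ne0$ and $|\xi|$ is bounded away from zero on the unit circle. We denote the mean value over the unit circle by $\la\cdot\ra$. The next proposition is the main estimate of the paper.

\begin{prop}\label{p-disc}
There are $T,C>0$ such that the following holds. Let $t\le T$ and $r=t^{9/20}$, and define $U$ by \eqref{e-U} in an $r$-chart. Then there is $t'\in[t,(1+Cr^2)t]$ such that every disc with $|z|\le r/4$ satisfies
$$U(D(0),t)\le\la U(D,t')\ra+Cr^4 .$$
\end{prop}

\begin{proof}
Throughout the proof, $t$ is fixed and small, and $s\in(0,t]$ is the running time. Choose $\delta=Cr^2$ so that $|\psi|\le\delta$ for $|z|\le3r/2$ and times at most $3t$. Put
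$$\lambda=e^{4\delta},\qquad\sigma(s)=t^2+\lambda s,\qquad \tilde\psi=\psi+2(\delta^2-\psi^2).$$
Then $\psi\le\tilde\psi\le2\delta$. By \eqref{e-psi},
\begin{equation}\label{e-tpsi}
\Delta\tilde\psi+2|\p\tilde\psi|_g^2\le\p_t\tilde\psi .
\end{equation}

{\sc Step 1: the functional.} Let $N=t^{-1/40}$ and $s_1=t^p$. The constants $p\ge2$ and $b\ge1$ will be chosen in Step 4, and the constants $C$ will not depend on them. On $\C^n$, define the convex function
$$\chi(z,s)=\Big(1+\frac s{s_1}\Big)^b\exp\Big(N\Big(\sqrt{1+\frac{|z|^2}{r^2}}-\sqrt{\frac54}\Big)+\frac{N^3s}{r^2}\Big).$$
Note that $N^3t/r^2=t^{1/40}$. So for small $t$ we have $\chi\le\delta^2$ on $\{|z|\le r/4\}$ and $\chi\ge e^{cN}$ on $\{|z|\ge3r/4\}$. The $k$-th derivatives of $\chi$ in $z$ are at most $C_k(N/r)^k\chi$, and
\begin{equation}\label{e-chi}
\p_s\chi=\Big(\frac b{s+s_1}+\frac{N^3}{r^2}\Big)\chi .
\end{equation}

Let $\vartheta(z)$ be a cutoff function which equals $1$ for $|z|\le r$ and vanishes for $|z|\ge3r/2$. On $\C^n\times(\C^n\setminus0)$, define
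\begin{align*}
U_-(\cdot,s)&=\vartheta\,U(\cdot,s)+(1-\vartheta)\log|\xi|^2,\\
U_+(\cdot,s)&=\vartheta\,(\log H+\tilde\psi)(\cdot,\sigma(s))+(1-\vartheta)\log|\xi|^2+\chi(\cdot,s).
\end{align*}
Since $\sigma\ge t^2$, Lemma \ref{l-basic} gives
\begin{equation}\label{e-crude}
U_-\le\log|\xi|^2+C,\qquad -C\log\tfrac1t\le U_+-\chi-\log|\xi|^2\le C .
\end{equation}
Set
$$J(D,s)=U_-(D(0),s)-\la U_+(D,s)\ra,\qquad\Psi(s)=\sup_DJ(D,s).$$
We will show that
\begin{equation}\label{e-goal}
\Psi(s)<\delta^2(1+s/t)\quad\text{for all }s\in(0,t].
\end{equation}
Taking $s=t$ then gives the proposition, with $t'=\sigma(t)$.

Multiplying $\xi$ by a scalar outer function does not change $J$. So we may normalize discs by $|\xi|=1$ on the circle, and then $|\xi(0)|\le1$. Write $\bar\chi=\la\chi(z,s)\ra$. If $J(D,s)\ge-1$, then \eqref{e-crude} and the convexity of $\chi$ give
\begin{equation}\label{e-apriori}
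\chi(z(0),s)\le\bar\chi\le C\log\tfrac1t,\qquad|z(0)|<3r/4,\qquad|\xi(0)|\ge t^C .
\end{equation}
In particular, $\Psi$ is finite, and it is locally Lipschitz wherever it is non-negative.

{\sc Step 2: $\limsup_{s\to0}\Psi(s)\le0$.} Let
$$P_1=\log|\xi|^2+\chi(z,0)-C\log\tfrac1t,$$
with $C$ as in \eqref{e-crude}. Define $P=\max\{U_0,P_1\}$ for $|z|<r$ and $P=P_1$ elsewhere. Since $P_1>U_0$ for $3r/4\le|z|<r$, the function $P$ is psh. By Lemma \ref{l-initial}(c) and \eqref{e-crude}, $P\le U_+(\cdot,0)$.

Suppose that $J(D_k,s_k)\ge\eta>0$ with $s_k\to0$. By \eqref{e-apriori}, we may assume that the centers $D_k(0)$ converge to a point $y$ with $\xi\ne0$. Let $D_k'$ be the translate of $D_k$ with center $y$. Since $\bar\chi$ is bounded,
$$\la U_+(D_k',0)\ra=\la U_+(D_k,s_k)\ra+o(1).$$
By Lemma \ref{l-initial}(a),
$$U_-(D_k(0),s_k)-o(1)\le P(y)\le\la P(D'_k)\ra\le\la U_+(D'_k,0)\ra .$$
So $J(D_k,s_k)\le o(1)$, which is a contradiction.

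{\sc Step 3: the second variation.} Suppose that \eqref{e-goal} fails, and let $s>0$ be the first time at which equality holds. Fix $\e\in(0,1)$. Let $D$ be a normalized disc with $J(D,s)\ge\Psi(s)-\eta$. In this step, $o(1)$ denotes a quantity which tends to $0$ as $\eta\to0$, for fixed $t,s,\e$.

Let $Y$ be a holomorphic map from the unit disc to $\C^{2n}$ with $|Y|\le\e^{-1/2}$. Consider the function $a\mapsto J(D+aY,s)$ of a small complex variable $a$. By \eqref{e-apriori}, its derivatives up to order three are bounded independently of $D$ and $Y$. It exceeds its value at $0$ by at most $\eta$. Taylor's formula therefore gives, uniformly in $Y$,
\begin{equation}\label{e-var}
\begin{split}
\p U_-(Y(0))&=\la\p U_+(Y)\ra+o(1),\\
\p\bar\p U_-(Y(0),Y(0))&\le\la\p\bar\p U_+(Y,Y)\ra+o(1).
\end{split}
\end{equation}

On the circle, write $\p\bar\p U_+=L'-L''$, where $L'$ and $L''$ are the positive and negative parts. Choose a measurable field of unit eigenvectors for the lowest eigenvalue of $\p\bar\p U_+$ where that eigenvalue is negative, and extend it by zero. Its Fej\'er means are bounded by $1$ and converge almost everywhere. After multiplication by a high power of the disc variable, each of them is an admissible $Y$ with $Y(0)=0$. So \eqref{e-var} implies $\la|L''|\ra=o(1)$.

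Define a bounded measurable Hermitian form on the circle by
$$A=L'+|\p U_+|^2+\e I.$$
Let $A_0=A[U_-]$ at the point $D(0)$. By \eqref{e-var} and the Cauchy--Schwarz inequality,
$$A_0(Y(0),Y(0))\le\la A(Y,Y)\ra+o(1).$$
By Lemma \ref{a-WM}, $A(v,v)=|Gv|^2$, where $G$ is a bounded holomorphic matrix function with $|G^{-1}|\le\e^{-1/2}$. Taking $Y=G^{-1}v$ with $|v|=1$, we obtain
$$A_0\le\hat A:=(1+o(1))\,|G(0)\,\cdot\,|^2 .$$
Now $F(|G\,\cdot\,|^2)=|(\Lambda^2G)\Pi|^2$, and $(\Lambda^2G)\Pi$ is a bounded holomorphic function. Hence
$$F(\hat A)\le(1+o(1))\exp\la\log F(A)\ra .$$

Let $q=\p_sU_-(D(0),s)$. By \eqref{e-apriori}, $U_-=U$ near the center. So \eqref{e-psi} and Lemma \ref{l-F}(b) give
$$q\le H(D(0),s)F(\hat A)\le e^{\delta+U_-(D(0),s)}F(\hat A).$$
We also have $U_-(D(0),s)\le\la U_+\ra+2\delta^2$. Combining these with Jensen's inequality,
\begin{equation}\label{e-q}
q\le(1+o(1))\,e^{2\bar\chi}\la Q\ra,\qquad Q:=e^{2\delta+U_+-2\chi}F(A)\ge0 .
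\end{equation}

{\sc Step 4: conclusion.} We estimate $Q$ on two parts of the circle.

Suppose first that $\chi\le N^{1/2}$. Then $|z|<3r/4$, so $U_+=\log H+w$ with $w=\tilde\psi+\chi$. Also $Q\le t^{-C}$, and $A$ differs from $A[U_+]$ by $L''+\e I$. Since $g\ge cI$,
$$\lambda(\Delta\chi+2|\p\chi|_g^2)\le CN^{5/2}r^{-2}\chi\le N^3r^{-2}\chi .$$
We have $Q\le\lambda HF(A)$. So Lemma \ref{l-F}(a), \eqref{e-tpsi} and \eqref{e-chi} give
\begin{align*}
Q&\le\lambda\big(\rho+\Delta w+|\p w|^2_g\big)+t^{-C}(|L''|+\e)\\
&\le\p_sU_+-\frac{b\chi}{s+s_1}+t^{-C}(|L''|+\e).
\end{align*}

Suppose next that $\chi>N^{1/2}$. Then $Q\le t^{-C}\chi^4e^{-\chi}\le1$. By Lemma \ref{l-basic}(b), $|\p_s(U_+-\chi)|\le C/(s+t^2)$. Since $s_1\le t^2$, for $b$ large we have
$$Q\le\p_sU_+-\frac{b\chi}{2(s+s_1)}.$$

Adding the two estimates,
\begin{equation}\label{e-Q}
\la Q\ra\le\la\p_sU_+\ra-\frac{b\bar\chi}{2(s+s_1)}+t^{-C}\e+o(1).
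\end{equation}
Moreover $Q\le t^{-C}$ on the whole circle. So \eqref{e-q} and \eqref{e-apriori} give $q\le t^{-C}$, and we fix $p$ so large that $q\le1/s_1$. By Lemma \ref{l-basic}(b) we also have $q\le C/s$. Hence $q\le C/(s+s_1)$, and
$$q\le e^{-2\bar\chi}q+2\bar\chi\max\{q,0\}\le\la Q\ra+\frac{C\bar\chi}{s+s_1}+o(1).$$
Fix $b\ge2C$. Then \eqref{e-Q} yields
$$\p_sJ(D,s)=q-\la\p_sU_+\ra\le t^{-C}\e+o(1).$$

By \eqref{e-apriori}, $\p_s^2J(D,\cdot)$ is bounded near $s$ by a constant $C'$ independent of $\eta$ and $\e$. So for small $h>0$,
$$\Psi(s-h)\ge J(D,s-h)\ge\Psi(s)-\eta-h\big(t^{-C}\e+o(1)\big)-C'h^2 .$$
Letting $\eta\to0$ and then $\e\to0$, we get $\Psi(s-h)\ge\Psi(s)-C'h^2$. But $\Psi(s-h)<\Psi(s)-h\delta^2/t$ by the choice of $s$. This is impossible for small $h$, so \eqref{e-goal} holds.
\end{proof}

\section{Curvature estimates}\label{s-curv}

Let $\ell(x,t)\ge0$ be the function of Lemma \ref{a-BCRW}. It is comparable to the negative part of the bisectional curvature of $g(t)$ at $x$. Put
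$$\beta(x,t)=\sum_{k=0}^9t^{1+k/2}|\nabla^k\Rm|(x,t).$$
By Lemma \ref{l-basic}, $\beta\le C$.

\begin{prop}\label{p-ell}
For $t\le T$ we have $\ell\le C_1K+Ct^{2/5}(1+\beta/t)$, where $C_1=C_1(n,\Lambda)$. In particular,
$$\ell\le Ct^{-3/5},\qquad\lim_{t\to0}\int_X(\ell-C_1K)^+\,dV_t=0.$$
\end{prop}

\begin{proof}
Fix $(x,t)$, and let $\e=t^{1/5}$ and $r=t^{9/20}$. The metric $g(t)/t$ has uniformly bounded geometry. Choose \K normal coordinates $w$ for it at $x$, up to order $9$. In these coordinates, the Taylor coefficients of the metric of orders $2$ to $9$ are universal polynomials, without constant term, in the covariant derivatives of the curvature at $x$. They are therefore at most $C\beta$.

Let $V$ be a vector and $\xi$ a covector at $x$, both of unit length in these coordinates. Let $\kappa$ be their bisectional curvature for $g(t)$. Consider the disc $D(\zeta)=(\e\zeta V,\xi)$ in the coordinates $w$. By Lemma \ref{l-basic}(a), it lies over the set $\{|z|\le r/4\}$ of the $r$-chart centered at $x$. Only the monomials $|\zeta|^{2k}$ have non-zero mean on the circle. Also $\ddb\psi\le CK\omega(t)$ by \eqref{e-psi}. Hence
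$$\la U(D,t)\ra-U(D(0),t)\le\e^2t(\kappa+CK)+C(\e^4\beta+\e^9).$$

Let $t'$ be as in Proposition \ref{p-disc}. Then $t'-t\le Cr^2t\le C\e^2t$. Time derivatives of the curvature are polynomials in its covariant derivatives. So Taylor's formula in space and time gives $t|\Rm|\le C(\beta+\e^9)$ along the disc for times in $[t,t']$. By \eqref{e-psi},
$$\la U(D,t')\ra-\la U(D,t)\ra\le Cr^2(\beta+\e^9+t).$$
Proposition \ref{p-disc} now implies
$$0\le\e^2t(\kappa+CK)+C\big((\e^4+r^2)\beta+\e^9+r^2t+r^4\big).$$
Dividing by $\e^2t=t^{7/5}$ proves the pointwise estimates.

For the integral estimate, constants may depend on $\omega_0$. Apply the Gagliardo--Nirenberg inequality on balls of radius $c\sqrt t$, using the bounds in Lemma \ref{l-basic}(b) for large $k$. It shows that $\beta(x,t)$ is at most $C$ times the $\frac45$-th power of the mean of $t|\Rm|$ over the ball centered at $x$. The total volume is bounded from above and below. So by H\"older's inequality,
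$$\int_X(\ell-C_1K)^+dV_t\le Ct^{2/5}+Ct^{1/5}\Big(\int_X|\Rm|\,dV_t\Big)^{4/5}.$$
For a \K metric, $|\Rm|\le C(R+C\ell)$. The integral $\int R\,dV_t$ is determined by cohomology, so it is bounded. It follows first that $\int\ell\,dV_t$ is bounded as $t\to0$, and then that the right side above tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-flow}]
By Lemmas \ref{l-basic} and \ref{l-initial}, it remains to prove the bound on $\BK$ and the convergence of the distances.

Fix $t\le T$ and define $r$ by $t=cr^2$. For $s\le t$, let $I(s)$ be the supremum of $\int_{\{|z|<r\}}\ell\,dV_s$ over the $r$-charts. In an $r$-chart, take a cutoff function $\vartheta$ which equals $1$ for $|z|\le r$ and vanishes for $|z|\ge3r/2$. Its support is covered by at most $C$ of the sets $\{|z|<r\}$ of other $r$-charts. By Lemma \ref{l-basic}(a), $|\Delta\vartheta|\le Cr^{-2}$ for $s\le t$. Since $\p_s\,dV_s=-R\,dV_s$, Lemma \ref{a-BCRW} and Proposition \ref{p-ell} give
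$$\frac d{ds}\int\vartheta\ell\,dV_s\le\int\big(\ell\Delta\vartheta+C\vartheta\ell^2\big)dV_s\le C\big(r^{-2}+s^{-3/5}\big)I(s).$$
The coefficient on the right is integrable. By Gronwall's inequality, $I(s)\le CI(s_0)$ for $0<s_0<s\le t$.

By Lemma \ref{l-basic}(c) and the Chern--Levine--Nirenberg inequality, the $g(s_0)$-volume of $\{|z|<r\}$ is at most $Cr^{2n}$. Letting $s_0\to0$ and using Proposition \ref{p-ell}, we obtain
$$I(s)\le CKr^{2n}\quad\text{for all }s\le t.$$
On $[t/2,t]$ the flow has bounded geometry at scale $r$, and $(\p_s-\Delta)\ell\le Cr^{-2}\ell$. The parabolic mean value inequality gives $\ell(\cdot,t)\le CK$, as required.

By Lemma \ref{a-dist}, $d_{g(t)}$ converges uniformly to a metric $d_0$. Since $\Ric\ge-C$ and $g(s)\to g_0$ in $L^1$, we have $e^{-Ct}g(t)\le g_0$. So $d_0\le d_{\omega_0}$. Conversely, let $h\le g_0$ be continuous and let $\e>0$. By Lemma \ref{l-initial}(a) and compactness, $g(t)\ge(1-\e)h$ for small $t$. So $d_0\ge d_h$, and therefore $d_0=d_{\omega_0}$.
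\end{proof}

\section{Applications}\label{s-app}

\subsection{Gromov--Hausdorff limits}

\begin{proof}[Proof of Theorem \ref{t-GH}]
Suppose that $Z=(X,d_{\omega_0})$. After scaling we may assume $K\le1$. The metrics $g(t)$ of Theorem \ref{t-flow} converge to $Z$ and satisfy $\BK\ge-CK$. Their volumes converge to $\int_X\omega_0^n>0$. This proves one direction of both (I) and (II).

Conversely, suppose that $Z$ is a non-collapsed limit. By Lemma \ref{a-limit}, there is a \KR flow $(X,g(t))$, $t\in(0,T]$, coming out of $Z$. It satisfies $\BK\ge-L$, $|\Rm|\le a/t$ and $\mathrm{inj}\ge\sqrt{t/a}$. If the lower bounds of the sequence tend to zero, then $L=0$.

As $t\downarrow0$, the metrics $e^{-nLt}g(t)$ increase and have bounded mass. So they converge in $L^1$ and almost everywhere to a closed form $\omega_0$. By Shi's estimates and \cite{TY}, each point has a holomorphic chart of size comparable to $\sqrt t$, in which $g(t)$ is uniformly equivalent to the Euclidean metric with bounded derivatives at scale $\sqrt t$. In such a chart, $g(t)$ has a potential $\varphi_t$ of size $O(t)$. For $s<t$, put
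$$\varphi_s=\varphi_t-\int_s^t\log\det g(s')\,ds'.$$
Since $|\log\det g(s')|\le C+C\log(t/s')$, these potentials converge uniformly as $s\to0$ to a potential $\varphi$ of $\omega_0$ with $|\varphi|\le Ct$. Hence $\omega_0$ is a singular \K metric. It has uniform charts, with $h_r$ a small constant multiple of $g(Tr^2)$.

The functions $\log H(\cdot,s)+L\varphi_s$ are psh. Up to a uniformly small error, they decrease to $\log H_0+L\varphi$. So $\BK(\omega_0)\ge-L$. Finally, $g(t)$ is the flow of Lemma \ref{a-weak}, by uniqueness. By Theorem \ref{t-flow}, $Z$ is isometric to $(X,d_{\omega_0})$.
\end{proof}

\subsection{Metrics with non-negative curvature}

\begin{proof}[Proof of Corollary \ref{c-Mok}]
By Theorem \ref{t-flow}, $X$ has a smooth \K metric with $\BK\ge0$. Now apply Lemma \ref{a-Mok}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-PK}]
Every point $y$ has a conical neighborhood. The dilations of this cone are holomorphic off the singular divisor and continuous, so they are holomorphic. A constant multiple of $d(y,\cdot)^2$ is a continuous function which is a potential of the flat metric off the divisor. It is therefore psh, and its complex Hessian puts no mass on the divisor. So the flat metric defines a singular \K metric $\omega_0$.

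Off the divisor, $\log H_0$ is psh. Near a general point of the divisor, where the cone angle is $2\pi\alpha\le2\pi$, there are holomorphic coordinates in which
$$H_0=|z_1|^{2-2\alpha}|\xi_1|^2+|\xi_2|^2+\dots+|\xi_n|^2 .$$
So $\log H_0$ is psh there as well. Psh functions extend across analytic sets of codimension two, so $\BK(\omega_0)\ge0$. In particular, $H_0$ is locally bounded.

Next we construct the charts. Up to holomorphic isometry there are finitely many tangent cones. By induction over the skeleta, there is $C$ with the following property: every small ball $B(x,r)$ is contained in a ball $B(y,R/2)$, where $r\le R\le Cr$ and $B(y,R)$ is conical with vertex $y$.

Fix a finite holomorphic atlas for the closed ball of radius $3/4$ in each tangent cone. In each of its charts, $\omega_0$ has a bounded potential and dominates a multiple of the Euclidean metric. Transplant these charts to the balls $B(y,R)$ by dilation. For a given $r$, the transition maps between the rescaled charts are holomorphic, and they are homotheties of the cone metrics with factors bounded above and below. They and their inverses are thus equicontinuous, so they have uniformly bounded derivatives on smaller balls. Patching the Euclidean metrics by a partition of unity over a $cr$-net gives the metrics $h_r$ of Definition \ref{d-charts}.

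By Theorem \ref{t-flow}, $g(t)$ has $\BK\ge0$ and $d_{g(t)}\to d_{\omega_0}$. We have $d_{\omega_0}\le d$, and the two metrics agree locally off the divisor. The divisor has zero $(2n-1)$-dimensional Hausdorff measure for $d$, hence also for $d_{\omega_0}$. By \cite[Theorem 3.9]{CC}, almost every pair of points is joined by a $d_{\omega_0}$-minimizing geodesic which avoids the divisor. So $d_{\omega_0}=d$.

Finally, apply Lemma \ref{a-Mok} to $g(t)$. The flow preserves the splitting of the universal cover, and it rescales the metric on a symmetric factor linearly in $t$. A factor of rank at least two would therefore be a non-flat factor of $g_0$. This is impossible, since $g_0$ is flat on an open set.
\end{proof}

\appendix
\section{Some auxiliary results}

The first result is Richberg's theorem, see \cite[Chapter I, 5.21]{De}.

\begin{lma}\label{a-Rich}
Let $\omega_0$ be a closed $(1,1)$-current on a compact complex manifold, with continuous local potentials. Suppose that $\omega_0\ge h$ for a continuous Hermitian metric $h$. Then for every $\e>0$ there is a smooth \K form $\omega_0+\ddb v\ge(1-\e)h$ with $|v|\le\e$.
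\end{lma}

The next result is from \cite{SoT,BG}; see also \cite{GZ}.

\begin{lma}\label{a-weak}
Let $\hat\omega$ be a \K form on a compact manifold, and let $v_0$ be a continuous $\hat\omega$-psh function. Then there is a unique \KR flow, smooth for $t>0$, whose potentials solve the parabolic Monge--Amp\`ere equation and converge uniformly to $v_0$ as $t\to0$. It exists as long as its cohomology class is K\"ahler. If smooth \K potentials converge uniformly to $v_0$, then the corresponding flows converge to this one, uniformly at the level of potentials and smoothly for $t>0$.
\end{lma}

The following two results are from \cite[Section 2 and Theorem 2]{BCRW}. The second also uses Hamilton's compactness theorem, as in \cite{LT}.

\begin{lma}\label{a-BCRW}
Along a \KR flow, let $\ell(x,t)$ be the least $l\ge0$ such that
$$R(V,\bar V,W,\bar W)\ge-l\big(|V|^2|W|^2+|g(V,\bar W)|^2\big)$$
for all $V,W\in T^{1,0}_xX$. Then $(\p_t-\Delta)\ell\le R\ell+C(n)\ell^2$ in the sense of barriers and of distributions.
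\end{lma}

\begin{lma}\label{a-limit}
Let $Z$ be a Gromov--Hausdorff limit of compact \K $n$-folds with bounded diameter, volume at least $v>0$ and $\BK\ge-\e_i$, where $\e_i\to\e\in[0,1]$. Then there is a \KR flow $g(t)$, $t\in(0,T]$, on a compact complex $n$-fold $X$, with $\BK\ge-a\e$, $|\Rm|\le a/t$ and $\mathrm{inj}\ge\sqrt{t/a}$ for some $a$. Moreover, $(X,d_{g(t)})$ converges to $Z$ as $t\to0$.
\end{lma}

We also use \cite[Lemma 3.1]{ST}, the factorization theorem of Wiener--Masani \cite{WM}, and the main theorem of \cite{Mok}.

\begin{lma}\label{a-dist}
Suppose that a Ricci flow on a compact manifold satisfies $-L\le\Ric\le a/t$ for $t\in(0,T]$. Then $d_{g(t)}$ converges uniformly as $t\to0$ to a metric inducing the manifold topology.
\end{lma}

\begin{lma}\label{a-WM}
Let $A$ be a bounded measurable family of Hermitian forms on $\C^m$, parametrized by the unit circle, with $A\ge\e I$. Then there is a bounded holomorphic map $G$ from the unit disc to $GL(m,\C)$ such that $|G^{-1}|\le\e^{-1/2}$ and $A(v,v)=|Gv|^2$ almost everywhere on the circle.
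\end{lma}

\begin{lma}\label{a-Mok}
The universal cover of a compact \K manifold with $\BK\ge0$ is holomorphically isometric to a product of a flat $\C^k$, projective spaces with metrics satisfying $\BK\ge0$, and irreducible compact Hermitian symmetric spaces of rank at least two with their symmetric metrics.
\end{lma}

\end{document}
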